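\documentclass[11pt,b5paper,notitlepage]{article}
\usepackage[b5paper, margin={0.5in,0.65in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,indentfirst,palatino}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{eg}[df]{Example}
\theoremstyle{plain}
\newtheorem{thm}[df]{Theorem}
\newtheorem{pp}[df]{Proposition}
\newtheorem{co}[df]{Corollary}
\newtheorem{lm}[df]{Lemma}
\newtheorem{Mthm}{Theorem}
\renewcommand{\theMthm}{\Alph{Mthm}}
\numberwithin{equation}{section}

\newcommand{\Vbb}{\mathbb V}
\newcommand{\Ubb}{\mathbb U}
\newcommand{\Mbb}{\mathbb M}
\newcommand{\Kbb}{\mathbb K}
\newcommand{\Cbb}{\mathbb C}
\newcommand{\Nbb}{\mathbb N}
\newcommand{\Zbb}{\mathbb Z}
\newcommand{\Pbb}{\mathbb P}
\newcommand{\id}{\mathbf 1}
\newcommand{\mc}{\mathcal}
\newcommand{\fk}{\mathfrak}
\newcommand{\scr}{\mathscr}
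\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Mhat}{\widehat{\mathcal M}}
\newcommand{\Vir}{\mathrm{Vir}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\bow}{\mathord{\bowtie}}

\title{Higher-genus Partition Functions of Holomorphic Vertex Operator Algebras: Geometrization and the Extremal Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}\sloppy
\setcounter{section}{-1}
\maketitle

\begin{abstract}
A holomorphic vertex operator algebra (VOA) $\Vbb$ of central charge $c$ has in each genus $g$ a partition function $Z_g$, a section of the $c/2$-th power of the Hodge line bundle on $\Mbar_g$. By \cite{Gui21}, these sections are the genus-$0$ correlation functions of the permutation twist fields of the tensor powers of $\Vbb$. Friedan and Shenker proposed that, conversely, a sequence $(Z_g)$ which factorizes on nodal curves should define a conformal field theory. For holomorphic VOAs, this is the geometrization conjecture of \cite{CC26}.

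In this article, we determine which factorizing sequences come from holomorphic VOAs: they are those satisfying an explicit finite rank condition. Those that come from unitary holomorphic VOAs are exactly the reflection positive ones, with no finiteness assumed.

Furthermore, we show that factorization alone is a weak condition once $c\geq32$. For every such $c\in8\Zbb$, the extremal character extends to partition functions in all genera which degenerate as those of an extremal VOA would. Thus Witten's higher-genus test for extremal theories is passed in every genus. This was known in genus $2$. The solutions have continuous parameters, and we deduce that the geometrization conjecture, without an additional hypothesis, fails for every $c\geq32$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivations from permutation orbifolds}

\subsubsection*{Twist fields and partition functions}

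Let $\Vbb$ be a VOA and let $\sigma$ be a permutation of a finite set $E$. Attaching a copy of $\Vbb$ to each orbit of $\sigma$ gives a $\sigma$-twisted $\Vbb^{\otimes E}$-module \cite{BDM02}, whose lowest vector is the \textbf{twist field} of $\sigma$. Gui \cite{Gui21} identified the genus-$0$ conformal blocks of such modules with the conformal blocks of $\Vbb$ on a branched covering of $\Pbb^1$, compatibly with sewing. Under this identification, twist fields become vacuum vectors.

Suppose that $\Vbb$ is holomorphic of central charge $c$. Its vacuum vector defines sections
\begin{align*}
Z_g^\Vbb\in H^0(\Mbar_g,\lambda^{\otimes c/2})
\end{align*}
of a power of the Hodge line bundle $\lambda$, cf. \cite{Cod19,CC26}. Every compact Riemann surface covers $\Pbb^1$. So the sequence $Z^\Vbb=(Z^\Vbb_g)$ carries the same information as the genus-$0$ correlation functions of all twist fields. \textit{The goal of this article is to decide which sequences occur.}

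\subsubsection*{The problem of Friedan and Shenker}

The sequence $Z^\Vbb$ factorizes: $Z_0^\Vbb=1$, and the value on a nodal curve is the product of the values on the components of the normalization. We call any sequence of sections with this property a \textbf{partition function} of central charge $c$. Friedan and Shenker \cite{FS87} proposed to take such data as the definition of a conformal field theory, and to recover the states and the fields from expansions at the boundary of moduli space. In \cite{CC26} these sequences are called group-like, and Conj. 10.6 there predicts that each of them comes from a holomorphic VOA.

\subsection{Motivations from extremal VOAs}

A holomorphic VOA is \textbf{extremal} \cite{Hoh95} if it agrees with its Virasoro subalgebra in all weights $n\leq c/24$. Its character is then determined by $c$. Witten \cite{Wit07} proposed the extremal VOAs with $c\in24\Zbb_+$ as duals of pure three-dimensional gravity. None is known for $c\geq48$.

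Near the boundary of $\Mbar_g$, the section $Z_g^\Vbb$ of an extremal VOA is prescribed up to order $\lfloor c/24\rfloor$ by lower genus data. So the existence of a section with these boundary values is a test for the existence of $\Vbb$. Witten formulated this test for hyperelliptic curves, using the twist fields of $\Vbb^{\otimes2}$. In genus $2$ it was verified for $c=48,72$ in \cite{GY07}, and for all $c\in24\Zbb_+$ by Gaberdiel, Keller and Volpato \cite{GKV10}. A conjectural sum over handlebodies was proposed for arbitrary genus in \cite{Yin08}. To our knowledge, existence in all genera was open for every $c\geq48$.

\subsection{Main results}

\subsubsection*{Geometrization}

A \textbf{diagram} is a finite union of Riemann spheres with marked points and local coordinates, in which each marked point carries a level $n\in\Nbb$ and some points of equal level are joined in pairs, called edges. The other points are the legs. If a diagram $\Gamma$ has no legs, we sew it along its edges, expand a partition function $Z$ in the sewing parameters, and let $Z(\Gamma)\in\Cbb$ be the coefficient specified by the levels.

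We say that $Z$ has \textbf{finite rank} if, for each $n$, antisymmetrizing sufficiently many edges of level $n$ always gives $0$. We say that $Z$ is \textbf{reflection positive} if joining diagrams to their mirror images defines positive semidefinite forms. See Def. \ref{df:rank}.

\begin{Mthm}[Cf. Thm. \ref{thm:main}]\label{A}
Let $Z$ be a partition function of central charge $c\in8\Zbb_+$.
\begin{enumerate}
\item $Z=Z^\Vbb$ for a holomorphic VOA $\Vbb$ if and only if $Z$ has finite rank.
\item $Z=Z^\Vbb$ for a unitary holomorphic VOA $\Vbb$ if and only if $Z$ is reflection positive.
\end{enumerate}
\end{Mthm}

Part 2 carries out the proposal of Friedan and Shenker for unitary holomorphic theories. The integrality of the character, the $C_2$-cofiniteness and the rationality of $\Vbb$ are all conclusions.

\subsubsection*{Extremal partition functions}

We say that $Z$ has \textbf{gap $k$} if, up to order $k$ in the sewing parameter, only Virasoro descendants of the vacuum pass through a node. See Def. \ref{df:gap}. The partition function of an extremal VOA has gap $\lfloor c/24\rfloor$.

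\begin{Mthm}[Cf. Thm. \ref{thm:ext}]\label{B}
Let $c\in8\Zbb$, $c\geq32$, and $1\leq k\leq c/24$. There exist partition functions of central charge $c$ with gap $k$. More precisely, for each $g\geq2$, every solution of the gap conditions in genus $<g$ extends to a solution in all genera.
\end{Mthm}

\textit{Thus there is no obstruction beyond genus one.} Thm. \ref{B} does not produce extremal VOAs, because the hypotheses in Thm. \ref{A} cannot be omitted:

\begin{Mthm}[Cf. Thm. \ref{thm:counter}]\label{C}
For each $c\in8\Zbb$ with $c\geq32$, there is a family $Z^{(t)}$ ($t\in\Cbb$) of linearly independent partition functions with gap $\lfloor c/24\rfloor$, of which at most finitely many come from holomorphic VOAs.
\end{Mthm}

For $c\geq32$, this disproves \cite[Conj. 10.6]{CC26} and answers the questions 10.5(ii) and (iii) of that paper in the negative.

\subsubsection*{Methods and related work}

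The proof of Thm. \ref{A} treats $Z$ as a function of graphs. Its first step adapts the invariant-theoretic characterization of vertex models in \cite{DGLRS12}. The passage from positivity to finite rank follows Szegedy \cite{Sze07}, and the inner product comes from the Doplicher--Roberts theorem \cite{DR89}. The use of that theorem to rebuild field theories from reflection positive partition functions has also been advocated by J. McNamara. The vertex operators are extracted as in Huang's geometric theory \cite{Hua97}. To prove holomorphicity, we use a zero estimate on elliptic curves, and then compare the two cycles of a torus in the manner of \cite{MS89,Hua08}.

For Thm. \ref{B}, we show that the gap conditions define a section on a thickening of the boundary of $\Mbar_g$, and extend it by Kawamata--Viehweg vanishing. The canonical class of $\Mbar_g$ is $13\lambda-2\delta$, which is why the method begins to work when $c>26$.

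\subsection{Future directions}

We do not decide the geometrization conjecture for $c=8,16,24$, nor the existence of extremal VOAs. By Cor. \ref{co:ext}, the latter is now a question about the solutions in Thm. \ref{B}. Assuming a conjecture of Segal, Stolz and Teichner, Lin and Pei \cite{LP23} exclude extremal theories for infinitely many $c$, including $c=48$. It would be interesting to derive their obstruction from finite rank or from positivity.

\subsection{Outline}

In Chapter 1, we explain how sections of the Hodge bundle are sewn, and give the definitions used above. Chapter 2 proves Thm. \ref{A}. Chapter 3 proves Thm. \ref{B} and is independent of Chapter 2. In Chapter 4, we prove Thm. \ref{C} and return to extremal VOAs.

\section{General results}

\subsection{The setting}

We fix $c\in8\Zbb_+$ and set $w=c/2$. All VOAs $\Vbb=\bigoplus_{n\in\Nbb}\Vbb(n)$ are CFT-type, have central charge $c$, and carry a nondegenerate invariant bilinear form with $(\id,\id)=1$. In particular, they are simple. We let $\bow_n\in\Vbb(n)\otimes\Vbb(n)$ be the inverse of this form. $\Vbb$ is \textbf{holomorphic} if it is $C_2$-cofinite and rational, and is its only irreducible module. It is \textbf{unitary} if it has an antilinear VOA automorphism $\theta$ such that $(\theta\,\cdot,\cdot)$ is an inner product \cite{CKLW18}. The $c/8$-th tensor power of the $E_8$ lattice VOA has both properties.

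Curves are compact and not necessarily connected. For a nodal curve $C$, set
\begin{align*}
\scr L_C=\big(\det H^0(C,\omega_C)\big)^{\otimes w}.
\end{align*}
Thus $\scr L=\lambda^{\otimes w}$. Since $w$ is even, $\scr L_C$ is canonically multiplicative under disjoint union, and is unchanged when a node is normalized. In particular, $\scr L_C=\Cbb$ if $C$ is \textbf{totally degenerate}, i.e., if its normalization is a union of spheres. We understand $\Mbar_0$ as a point and $\Mbar_1$ as $\Mbar_{1,1}$. So sections of $\scr L$ on $\Mbar_1$ are modular forms of weight $w$.

A \textbf{type} $\fk t$ specifies the genus and the set of marked points of each component of a smooth curve. We write $I$ for the set of all marked points. Let $\Mhat_{\fk t}$ be the moduli space of such curves with a formal local coordinate at each marked point, and set
\begin{align*}
\mc P_{\fk t}=H^0(\Mhat_{\fk t},\scr L).
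\end{align*}
For the connected type of genus $g$ with $I=\{1,\dots,r\}$ we write $\mc P_{g,r}$. These spaces have countable dimension, and $\mc P_{\fk t}$ is a tensor product of them. Sections are pulled back without change of notation when marked points are added. We add such points whenever stability requires it.

Let $\zeta$ be the standard coordinate of $\Cbb$. The \textbf{cylinder} is $\fk Q=(\Pbb^1;0,\infty;\zeta,1/\zeta)$.

\subsection{Sewing sections of the Hodge bundle}

Let $\Ubb$ be a holomorphic VOA. We use the following known results. See \cite[Ch. 17]{FB04} and \cite{DGT21} for (F2), \cite{DGT22a,Gui24} for (F3), and \cite{DGT22a,DGT22b,CC26} for (F1).
\begin{enumerate}[label=(F\arabic*)]
\item The coinvariants of $\Ubb$ form a line bundle on $\Mbar_{g,r}$ which does not depend on the marked points and is isomorphic to $\scr L$. So each $u\in\Ubb^{\otimes I}$ defines a section $[u]\in\mc P_{\fk t}$. These sections extend to nodal curves and generate $\scr L$.

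\item For each $i\in I$, the Virasoro algebra of central charge $c$ acts on $\scr L$ by first order differential operators $L^i_m$, and $L_m^i[u]=[L_m^iu]$. These actions commute with each other and come from an action of $\frac c2$ times the logarithmic Atiyah algebra of $\lambda$. The symbol of $L^i_m$ is the variation of the curve by the vector field $\xi^{m+1}\partial_\xi$, where $\xi$ is the coordinate at $i$. The symbols at one point of each component span all tangent directions. A meromorphic vector field on the curve with poles only at the marked points gives the zero variation. The $L_m^i$ with $m\geq0$ generate the changes of $\xi$, and $L^i_{-1}$ moves the point.

\item Let $x,y\in I$ have coordinates $\xi,\varpi$. Sewing by $\xi\varpi=q$ turns a curve $\fk X$ of type $\fk t$ into a family $\fk X_q$ over $\Cbb[[q]]$, whose generic fiber has some type $\fk t'$. There is an isomorphism $\scr L_{\fk X_q}\simeq\scr L_{\fk X}[[q]]$, defined in families, which sends $[u]$ to $\sum_n[u\otimes\bow_n]q^n$.
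\end{enumerate}

The totally degenerate curves form a connected proper locus on which $[\id]$ does not vanish. We normalize the isomorphism in (F1) so that $[\id]=1$ there. At $q=0$, the isomorphism in (F3) is then the canonical one: the two differ by a function on a proper connected stack, and this function is $1$ at the totally degenerate curves.

Evaluating a section on $\fk X_q$ and applying (F3) gives the \textbf{sewing expansion}
\begin{align*}
\scr S_{xy}:\mc P_{\fk t'}\rightarrow\mc P_{\fk t}((q)).
\end{align*}
It is also defined on local sections. It is injective because sewing is dominant. If a section is regular at nodal curves, its expansion is a power series. We write $\scr S$ for the expansion along several pairs.

\begin{lm}\label{lm:sew}
Let $F$ be a local section of $\scr L$, and write $\scr S_{xy}F=\sum F_nq^n$.
\begin{enumerate}[label=(\arabic*)]
\item $\scr S_{xy}$ commutes with $L_m^i$ for $i\neq x,y$, with the expansions along other pairs, and with adding marked points.
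\item $L^x_mF_n=L^y_{-m}F_{n-m}$ for all $m\in\Zbb$, and $L_0^xF_n=nF_n$.
\item If $L_0^iF=nF$, then the expansion of $F$ obtained by sewing $\fk Q$ to the point $i$ is $q^nF$.
\item The operators $L_m^i$ and $\scr S_{xy}$ do not depend on $\Ubb$.
\end{enumerate}
\end{lm}

\begin{proof}
Locally $F=f\cdot[u]$ for a function $f$. For $[u]$, parts (1)--(3) follow from (F2) and (F3), since $L_m$ and $L_{-m}$ are transposes. By the Leibniz rule, it remains to treat $f$, for which they are statements about the family $\fk X_q$. Part (1) is clear. Part (2) holds because rescaling $\xi$ rescales $q$, and because for $m\geq0$ the vector field $\xi^m(\xi\partial_\xi-\varpi\partial_\varpi)$ is regular on the neck and restricts to $\xi^{m+1}\partial_\xi$ and $-q^m\varpi^{1-m}\partial_\varpi$ at its two ends. The case $m<0$ is symmetric. Part (3) holds because sewing $\fk Q$ replaces the coordinate $\xi$ by $\xi/q$.

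We prove (4). In genus $0$, $L^i_m[\id]$ is a correlation function of the conformal vector, so it depends only on $c$. In genus $g\geq1$, two actions of the Atiyah algebra differ by a logarithmic $1$-form on $\Mbar_{g,r}$, which is zero because $H^1(\mc M_{g,r},\Cbb)=0$. Two sewing isomorphisms differ by a series of functions $1+\sum_{n>0}f_nq^n$. Add a marked point to each component. By (1), $f_n$ is killed by all variations at these points, so it is constant. By (2), $nf_n=0$.
\end{proof}

\begin{eg}\label{eg:tate}
Sewing the two points of $\fk Q$ gives the Tate curve $\Cbb^\times/q^\Zbb$. For the tensor power of the $E_8$ lattice VOA, $[\id]$ is the modular form $E_4^{c/8}$, and its expansion is the graded dimension $E_4^{c/8}\prod_{n\geq1}(1-q^n)^{-c}$. Hence the isomorphism in (F3) sends $(d\zeta/\zeta)^{\otimes w}$ to $\prod_{n\geq1}(1-q^n)^{-c}$.
\end{eg}

\subsection{Partition functions, gaps, and diagrams}

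Let $\Vir=\bigoplus_n\Vir(n)$ be the universal Virasoro VOA of central charge $c$. It is simple since $c>1$. Let $D_n=D_n^{xy}$ be a polynomial in the operators $L^x_{-m},L^y_{-m}$ ($m\geq2$) which sends $\id\otimes\id$ to the element $\bow_n$ of $\Vir\otimes\Vir$. For instance,
\begin{align*}
D_0=1,\qquad D_1=0,\qquad D_2=\tfrac2cL^x_{-2}L^y_{-2}.
\end{align*}
Set $D_n=0$ for $n<0$. Suppose $F$ is pulled back from the type without $x,y$. Then $F$ is killed by $L^x_m$ and $L^y_m$ for $m\geq-1$, so it generates a quotient of $\Vir\otimes\Vir$. Therefore
\begin{align}\label{eq:D}
L^x_mD_nF=L^y_{-m}D_{n-m}F,\qquad L_0^xD_nF=nD_nF.
\end{align}

Consider a sequence $Z=(Z_g)_{g\in\Nbb}$ with $Z_g\in H^0(\Mbar_g,\scr L)$ and $Z_0=1$. Taking products over the components gives an element of each $\mc P_{\fk t}$, also denoted by $Z$.

\begin{df}\label{df:gap}
Let $k\in\Nbb$. We say that $Z$ satisfies the \textbf{gap-$k$ condition in genus $g$} if
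\begin{align}\label{eq:gap}
\boxed{~\scr S_{xy}Z\equiv\sum_{n=0}^kq^nD_nZ\pmod{q^{k+1}}~}
\end{align}
for every type with $I=\{x,y\}$ whose sewing is connected of genus $g$. If this holds for all $g$, then $Z$ has \textbf{gap $k$}. A sequence with gap $0$ is called a \textbf{partition function}.
\end{df}

For a holomorphic VOA $\Vbb$, set $Z^\Vbb=[\id]$. This is a partition function. By (F2) and (F3), it has gap $k$ if $\Vbb(n)=\Vir(n)$ for $n\leq k$.

Let $Z$ be a partition function. Diagrams were defined in the Introduction. If $\Gamma$ is \textbf{closed}, i.e., has no legs, and its edges $e$ have levels $n_e$, then $Z(\Gamma)$ is the coefficient of $\prod_eq_e^{n_e}$ in $\scr SZ$, evaluated at the spheres of $\Gamma$. It is multiplicative under disjoint union. By Lemma \ref{lm:sew}, it is unchanged if a cylinder with both levels $n_e$ is inserted in an edge $e$. The \textbf{mirror image} $\overline\Gamma$ is obtained by conjugating the complex structures and the local coordinates. We write $\Gamma\#\Gamma'$ for the diagram obtained by joining corresponding legs.

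\begin{df}\label{df:rank}
$Z$ has \textbf{finite rank} if for each $n$ there is $d_n\in\Nbb$ with the following property. Let $(x_i,y_i)$, $1\leq i\leq d_n+1$, be distinct edges of level $n$ in a closed diagram $\Gamma$, and let $\Gamma_\sigma$ have the edges $(x_i,y_{\sigma(i)})$ instead. Then
\begin{align}\label{eq:rank}
\sum_{\sigma\in S_{d_n+1}}\sgn(\sigma)Z(\Gamma_\sigma)=0.
\end{align}
$Z$ is \textbf{reflection positive} if the matrix $\big(Z(\overline{\Gamma_i}\#\Gamma_j)\big)_{i,j}$ is positive semidefinite for any finitely many diagrams $\Gamma_i$ whose legs have the same labels and levels.
\end{df}

\section{Relating partition functions and holomorphic VOAs}

\begin{thm}[Main Theorem]\label{thm:main}
A partition function $Z$ is of the form $Z^\Vbb$ for a holomorphic VOA $\Vbb$ if and only if it has finite rank. It is of this form with $\Vbb$ unitary if and only if it is reflection positive.
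\end{thm}

The ``only if'' parts are easy. By (F3), $Z^\Vbb(\Gamma)$ is the contraction of the tensors $u\mapsto[u]$ attached to the spheres of $\Gamma$. So \eqref{eq:rank} holds with $d_n=\dim\Vbb(n)$. If $\Vbb$ is unitary, the tensor of $\overline\Gamma$ is the $\theta$-conjugate of that of $\Gamma$, and the matrix in Def. \ref{df:rank} is a Gram matrix. The rest of this chapter proves the ``if'' parts.

\subsection{From partition functions to correlation functions}

\begin{df}
A \textbf{system of correlation functions} for $Z$ consists of an orthogonal sum $\Vbb=\bigoplus_{n\in\Nbb}\Vbb(n)$ of finite-dimensional spaces with nondegenerate symmetric bilinear forms, and linear maps $\Phi:\Vbb^{\otimes I}\rightarrow\mc P_{\fk t}$ for all types. We require that $\Phi$ is compatible with relabeling and with disjoint union, equals $Z$ when $I=\emptyset$, equals the bilinear form on $\fk Q$, and satisfies
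\begin{align}\label{eq:Phi}
\boxed{~\scr S_{xy}\Phi(v)=\sum_{n\in\Nbb}q^n\,\Phi(v\otimes\bow_n)~}
\end{align}
\end{df}

\begin{pp}\label{pp:system}
If $Z$ has finite rank, it admits a system of correlation functions.
\end{pp}

\begin{proof}
\textbf{Step 1.} We first allow components of any genus. Fix a basis of each $\mc P_{g,r}$ with $r\geq1$. A \emph{vertex} is a basis vector $e\in\mc P_{g,r}$ together with levels $n_1,\dots,n_r$. A \emph{graph} is a finite family of vertices with some marked points of equal level joined in pairs. For a closed graph $\Gamma$, the relevant coefficient of $\scr SZ$ lies in a tensor product of spaces $\mc P_{g,r}$. Let $Z(\Gamma)$ be its coordinate along the tensor product of the vectors $e$. Relation \eqref{eq:rank} holds for graphs too. Indeed, it asserts the vanishing of an element of some $\mc P_{\fk t}$, and this can be checked after expanding each component at a sphere with $g$ sewn pairs, because $\scr S$ is injective.

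Call a linear combination of graphs with the same legs \emph{negligible} if each way of completing it to a combination of closed graphs has value $0$.

Let $E(n)=\Cbb^{d_n}$ with its standard form, and let $G=\prod_nO(E(n))$. Attach to each vertex a generic tensor in $E(n_1)\otimes\cdots\otimes E(n_r)$, and let $R$ be the polynomial ring in the entries of all these tensors. Contraction sends a graph to a $G$-invariant tensor with entries in $R$. By the first fundamental theorem for orthogonal groups, all invariant tensors are combinations of these contractions and the inverse forms. By the second fundamental theorem, the linear relations among the contractions of closed graphs are spanned by the alternating sums in \eqref{eq:rank}. (See \cite{GW09,DGLRS12}. Both statements reduce to the multilinear case by polarization.) Hence $Z$ defines an algebra homomorphism $\epsilon:R^G\rightarrow\Cbb$.

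Let $\rho$ denote the Reynolds operator of $G$, and set
\begin{align*}
J=\{f\in R:\epsilon(\rho(fh))=0\text{ for all }h\in R\}.
\end{align*}
This is a proper ideal containing $f-\epsilon(f)$ for each $f\in R^G$. It also contains each entry $(T,v)$ of the tensor $T$ of a negligible combination. Indeed, $\rho((T,v)h)=(T,\rho(hv))$, and $\rho(hv)$ is an invariant tensor. Since $R$ has countable dimension over $\Cbb$, a maximal ideal containing $J$ has residue field $\Cbb$. So we obtain numerical tensors $T_e$ for the vertices such that
\begin{gather}\label{eq:tensors}
\begin{array}{c}
\text{each closed graph $\Gamma$ contracts to $Z(\Gamma)$,}\\
\text{and each negligible combination contracts to $0$.}
\end{array}
\end{gather}

\textbf{Step 2.} Fix $g,r$ and the levels. For each way $\Gamma$ of completing such a vertex to a closed graph, form the finite sum $\sum_eZ(e\#\Gamma)e\in\mc P_{g,r}$. By \eqref{eq:tensors}, it depends linearly on the tensor of $\Gamma$, which lies in a finite-dimensional space. So these elements span a finite-dimensional subspace $W\subset\mc P_{g,r}$. If the $e$-coordinate vanishes on $W$, then $e$ is negligible and $T_e=0$. Thus
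\begin{align*}
\Phi(v)=\sum_e(T_e,v)\,e
\end{align*}
is a finite sum, and takes values in $W$. Extend it multiplicatively to all types, using $Z$ on unmarked components.

Each coordinate of \eqref{eq:Phi} is a finite linear relation among contractions of graphs. After any completion it holds, because expansions along different pairs commute. So it holds by \eqref{eq:tensors}. The same argument gives compatibility with relabeling.

By Lemma \ref{lm:sew}-(2), $L_0^i$ acts on $W$ by $n_i$. The automorphisms $\zeta\mapsto a\zeta$ then show that the symmetric form $\Phi|_{\fk Q}$ pairs only equal levels. Write it as $(p\,\cdot,\cdot)$. By \eqref{eq:Phi} and Lemma \ref{lm:sew}-(3), $\Phi$ is unchanged if $p$ is applied to any argument. In particular $p^2=p$. Take $\Vbb(n)=pE(n)$.
\end{proof}

\begin{pp}\label{pp:positive}
If $Z$ is reflection positive, then it has finite rank. Moreover, it admits a system of correlation functions with an antilinear graded involution $\theta$ such that $(\theta\,\cdot,\cdot)$ is an inner product, and $\theta$ sends the tensor of each diagram to that of its mirror image.
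\end{pp}

\begin{proof}
Fix $n$, and let $d$ be the value of a cylinder whose two ends are joined at level $n$. Let $A_m$ be the alternating sum, over $\sigma\in S_m$, of $m$ cylinders of level $n$ connecting $m$ legs to $m$ other legs according to $\sigma$. Then
\begin{align*}
Z(\overline{A_m}\#A_m)=m!\cdot d(d-1)\cdots(d-m+1).
\end{align*}
This is nonnegative for all $m$, so $d\in\Nbb$. For $m=d+1$ it vanishes. By the Cauchy--Schwarz inequality, $A_{d+1}$ pairs to zero with every diagram. This is \eqref{eq:rank} with $d_n=d$.

Now divide the legs of diagrams into inputs and outputs. Modulo those combinations which pair to zero with all diagrams, we get a symmetric tensor category whose objects are sequences of levels. The cylinders give the identity morphisms, the symmetries, and a symmetric self-duality of each object. The unit object has endomorphism ring $\Cbb$, since $Z$ is multiplicative. The morphism spaces are finite-dimensional by Prop. \ref{pp:system}. Taking mirror images is a $*$-operation, and $\Tr(f^*f)>0$ for $f\neq0$.

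After adding direct sums and subobjects, we have a symmetric $C^*$-tensor category with conjugates and simple unit. By the Doplicher--Roberts theorem \cite[Thm. 6.1]{DR89}, it has a symmetric tensor $*$-functor to finite-dimensional Hilbert spaces. Let $E(n)$ be the image of the level $n$. The self-duality becomes a symmetric bilinear form whose inverse is its adjoint. So the inner product is $(\theta\,\cdot,\cdot)$ for an antiunitary involution $\theta$, and mirror images have $\theta$-conjugate tensors.

On the finite-dimensional space $W$ in Step 2 above, every linear functional is a combination of evaluations of sewing coefficients at spheres, since these separate the elements of $\mc P_{g,r}$. So each vertex defines a morphism of our category, and hence a tensor. These tensors satisfy \eqref{eq:tensors}. Apply Step 2 to them; now $p=1$.
\end{proof}

\subsection{From correlation functions to vertex operators}

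We fix a system $(\Vbb,\Phi)$ for $Z$.

\begin{pp}\label{pp:voa}
$\Vbb$ is a CFT-type VOA of central charge $c$ for which the given form is invariant, and $L_m^i\Phi(v)=\Phi(L_m^iv)$. On spheres with M\"obius coordinates, $\Phi$ gives the correlation functions of $\Vbb$. In the situation of Prop. \ref{pp:positive}, $\Vbb$ is unitary.
\end{pp}

\begin{proof}
\textbf{Step 1.} Sew $\fk Q$ to a marked point $i$ carrying a vector of $\Vbb(n)$. By \eqref{eq:Phi} and Lemma \ref{lm:sew}-(2), $\Phi(v)$ has $L_0^i$-weight $n$ and is killed by $L^i_m$ for $m>n$. Define $L_m$ on $\Vbb$ by
\begin{align*}
(L_mv,v')=\big(L^1_m\Phi(v\otimes v')\big)\big|_{\fk Q}.
\end{align*}
The automorphisms of the cylinder show that $L_m\Vbb(n)\subset\Vbb(n-m)$. Sew $\fk Q$ to the point $i$ again, and apply $L_m$ at its free end to both sides of \eqref{eq:Phi}. By Lemma \ref{lm:sew}-(1,3), we get $L^i_m\Phi(v)=\Phi(L_m^iv)$. Since $\Phi|_{\fk Q}$ is nondegenerate, $\Vbb$ is a Virasoro module of central charge $c$, graded by $L_0$.

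Sewing the two ends of $\fk Q$ gives $\dim\Vbb(0)=Z_0=1$. For $v\in\Vbb(0)$, the function $\Phi(v)$ on one-pointed spheres is independent of the coordinate, so it equals $(\id,v)$ for some $\id\in\Vbb(0)$. Sew a one-pointed sphere to any curve and take the constant term of \eqref{eq:Phi}. This gives $\Phi(v\otimes\id)=\Phi(v)$. In particular, $(\id,\id)=1$ and $L_m\id=0$ for $m\geq-1$.

\textbf{Step 2.} Define
\begin{align*}
(Y(a,z)b,b')=\Phi(b'\otimes a\otimes b)\big|_{(\Pbb^1;\,\infty,z,0;\,1/\zeta,\zeta-z,\zeta)}.
\end{align*}
For homogeneous vectors, scaling shows that this is a multiple of $z^{\wt b'-\wt a-\wt b}$. Step 1 gives the vacuum, creation and $L_{-1}$-derivative properties.

When two spheres are sewn along M\"obius coordinates, the isomorphism in (F3) sends $1$ to $1$, since one-point functions of $\Ubb$ vanish in positive weight. So \eqref{eq:Phi} shows that the matrix coefficients of
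\begin{align*}
Y(a_1,z_1)Y(a_2,z_2),\qquad Y(a_2,z_2)Y(a_1,z_1),\qquad Y(Y(a_1,z_1-z_2)a_2,z_2)
\end{align*}
are the three expansions of one regular function on $\{z_1z_2(z_1-z_2)\neq0\}$, namely the value of $\Phi$ on the sphere marked at $\infty,z_1,z_2,0$. This implies the Jacobi identity \cite[Ch. 3]{FHL93}. Sewing more spheres identifies all the genus-$0$ correlation functions.

Consider the vector field $(\zeta-z)^{-1}\partial_\zeta$. It shows that, at the above three-pointed sphere, the operator
\begin{align*}
L^{z}_{-2}-\sum_{m\geq-1}z^{-m-2}L^{0}_m-\sum_{m\geq2}z^{m-2}L^\infty_m
\end{align*}
has zero symbol. (The superscripts name the marked points.) So it is a scalar there. The scalar is $0$, as one sees by applying it to $[\id]=1$. In the same way, the vector field $\zeta^{m+1}\partial_\zeta$ on $\fk Q$ gives $(L_mv,v')=(v,L_{-m}v')$. Hence $Y(\omega,z)=\sum L_mz^{-m-2}$ for $\omega=L_{-2}\id$. So $\Vbb$ is a VOA. The invariance of the form follows by applying $\zeta\mapsto1/\zeta$ and changing the coordinate at $z$.

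In the situation of Prop. \ref{pp:positive}, the spheres defining $\id$, and those defining $Y(\cdot,z)$ for real $z$, are their own mirror images. So $\theta$ preserves $\id$ and $Y$. It commutes with $L_2$, which generates real changes of coordinate, and hence with its transpose $L_{-2}$. Thus $\theta\omega=\omega$.
\end{proof}

\subsection{$\Vbb$ is $C_2$-cofinite}

Let $\mc U$ be the operator for the change of coordinate from $\log\zeta$ to $\zeta-1$ at the point $1$. For $v\in\Vbb(N)$, evaluate $\Phi(v)$ on elliptic curves with a flat coordinate. This gives a modular form $f_v$ of weight $w+N$. By \eqref{eq:Phi} and Example \ref{eg:tate},
\begin{align}\label{eq:trace}
f_v(q)=\prod_{n\geq1}(1-q^n)^c\cdot\Tr_\Vbb\,Y(\mc Uv,1)q^{L_0}.
\end{align}
We extend $v\mapsto f_v(q)$ linearly. Note that $f_\id=Z_1\neq0$.

\begin{pp}\label{pp:C2}
$\Vbb$ is $C_2$-cofinite.
\end{pp}

\begin{proof}
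Let $\Kbb$ be the orthogonal complement of $C_2(\Vbb)$. It is graded and $L_2$-invariant, and it is killed by $L_1$ and by $L_m$ for $m\geq3$. If $\phi\in\Kbb(N)$ and $\wt a+\wt b<N$, then the weight $N$ part of $Y(a,z)b$ lies in $C_2(\Vbb)$. Changes of coordinate do not raise weights. Hence
\begin{align}\label{eq:vanish}
(Y(\phi,1)a,b)=0\qquad\text{if }\phi\in\Kbb(N)\text{ and }\wt a+\wt b<N.
\end{align}
We show that the class of $\omega$ is nilpotent in $\Vbb/C_2(\Vbb)$ and generates an ideal of finite codimension. This will finish the proof.

\textbf{Step 1.} Suppose that $L_{-2}^{N/2}\id\notin C_2(\Vbb)$. Choose $\phi\in\Kbb(N)$ with $L_2^{N/2}\phi=\id$. On $\Kbb$ we have $\mc U^{-1}=e^{s_0L_2}$, where $s_0\neq0$ because $\log\zeta$ has nonzero Schwarzian derivative. Set
\begin{align*}
P=\sum_j\frac{(s_0s)^j}{j!}f_{L_2^j\phi}\quad\in\Cbb[s,E_4,E_6].
\end{align*}
If $s$ is given weight $2$, then $P$ is nonzero and homogeneous of weight $w+N$. By \eqref{eq:trace} and \eqref{eq:vanish}, the $j$-th derivative of $P$ in $s$ at $s=1$ is $O(q^{N/2-j})$. So $P$ vanishes to order at least $N/2$ at $(s,q)=(1,0)$.

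Write $P$ as a polynomial in $s$, $A=E_4-s^2$ and $B=E_6-s^3$. The linear terms of $A$ and $B$ at $(1,0)$ are $240q-2(s-1)$ and $-504q-3(s-1)$. So $A/s^2$ and $B/s^3$ are local coordinates, and each monomial of $P$ has degree at least $N/2$ in $A,B$. Its weight is then at least $2N$. Therefore $N\leq w$.

\textbf{Step 2.} Suppose that $0\neq\phi\in\Vbb(N)$ is orthogonal to $C_2(\Vbb)+L_{-2}\Vbb$. Then $\phi\in\Kbb$ is primary. Choose $\phi'\in\Vbb(N)$ with $(\phi,\phi')\neq0$. Let $F$ be the value of $\Phi(\phi\otimes\phi')$ on elliptic curves with flat coordinates and marked points $u,0$. By \eqref{eq:Phi}, its leading term at $u=0$ is $\pm(\phi,\phi')Z_1u^{-2N}$. So $F\neq0$.

These data are parametrized by the values $(\wp,\wp',\wp'')$ at $u$, because $g_2=12\wp^2-2\wp''$ and $g_3=4\wp^3-g_2\wp-\wp'^2$. They form the complement of the discriminant in $\Cbb^3$. By \eqref{eq:Phi}, $F$ has no pole along the discriminant. So $F$ is a polynomial in $\wp,\wp',\wp''$. It is homogeneous of weight $w+2N$ when these variables have weights $2,3,4$.

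Take two copies of $(\Pbb^1;0,1,\infty)$, and sew the point $0$ of each to the point $\infty$ of the other, with parameters $q_1,q_2$. The result is $\Cbb^\times/(q_1q_2)^\Zbb$ with marked points $q_1$ and $1$. In the flat coordinate $\log\zeta$ we have, up to terms of order two,
\begin{align*}
\wp=\tfrac1{12}+q_1+q_2,\qquad\wp'=q_1-q_2,\qquad\wp''=q_1+q_2.
\end{align*}
Since $\mc U\phi=\phi$, \eqref{eq:Phi} and \eqref{eq:vanish} show that $F$ vanishes to order at least $N$ at $q_1=q_2=0$. As $\wp'/\wp^{3/2}$ and $\wp''/\wp^2$ are local coordinates there, each monomial of $F$ has degree at least $N$ in $\wp',\wp''$. Hence $3N\leq w+2N$, i.e., $N\leq w$.
\end{proof}

\subsection{$\Vbb$ is holomorphic}

\begin{pp}\label{pp:unique}
Every irreducible $\Vbb$-module $\Mbb$ is isomorphic to $\Vbb$.
\end{pp}

\begin{proof}
Let $h$ be the lowest weight of $\Mbb$ and of its contragredient $\Mbb'$. Let $P_0$ be the projection onto the lowest weight space. For either module, we have the intertwining operator $\mc Y(m,x)v=e^{xL_{-1}}Y(v,-x)m$, where $v\in\Vbb$. Its adjoint $\mc E$ takes values in $\Vbb\{x\}$ and is defined by
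\begin{align}\label{eq:adj}
(v,\mc E(m,x)m')=\big\langle\mc Y(e^{xL_1}e^{\pi iL_0}x^{-2L_0}m,x^{-1})v,m'\big\rangle,
\end{align}
cf. \cite[Sec. 5.4, 5.5]{FHL93}. For homogeneous $m\in\Mbb$ and $m'\in\Mbb'$, set
\begin{align*}
\psi_1&=\Tr_\Vbb\,\mc E(\mc Um',1)q_1^{L_0}\mc Y(\mc Um,1)q_2^{L_0}\quad\in q_1^h\Cbb[[q_1,q_2]],\\
\psi_2&=\Tr_\Vbb\,\mc E(\mc Um,1)q_2^{L_0}\mc Y(\mc Um',1)q_1^{L_0}\quad\in q_2^h\Cbb[[q_1,q_2]].
\end{align*}
These are sewings of conformal blocks on two three-pointed spheres. Since $\Vbb$ is $C_2$-cofinite, they converge absolutely for $|q_1|,|q_2|<1$ by \cite[Thm. 13.1]{Gui24}. Write $q_1=x=e^{2\pi iz}$ and $q_1q_2=q=e^{2\pi i\tau}$. Then $\psi_1(z)$ and $\psi_2(z)$ are holomorphic on the strip $0<\mathrm{Im}\,z<\mathrm{Im}\,\tau$. Under $z\mapsto z+1$, they are multiplied by $e^{2\pi ih}$ and $e^{-2\pi ih}$ respectively. Below, a \emph{constant} is a nonzero number independent of $m,m',z,\tau$.

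\textbf{Step 1.} We continue $\psi_1$ across the real axis. For $v,v'\in\Vbb$, translation covariance gives
\begin{align*}
(v',\mc E(m',1)\mc Y(m,x)v)=(v',e^{xL_{-1}}\mc E(m',1-x)Y(v,-x)m).
\end{align*}
By the Jacobi identity for $\mc E$, this is $(1-x)^{-2h}$ times a rational function with poles only at $0,1,\infty$. By commutativity and skew-symmetry, its expansion at $x=1$ is $(v',Y(\mc E(m',1-x)m,x)v)$. In particular, the order of the pole at $1$ is bounded independently of $v,v'$. Hence
\begin{align*}
\psi_1=x^h(1-x)^{-2h-K}\sum_nQ_n(x)q^n
\end{align*}
for an integer $K$ and Laurent polynomials $Q_n$.

The same applies to $\psi_2(z+\tau)$. Up to a constant, it has the same expansion at $x=1$, because the two operators $\mc E$ are related by skew-symmetry up to a constant. So it is given by the same $Q_n$. Therefore $\sum Q_n(x)q^n$ converges locally uniformly on $|q|<|x|<1$ and on $1<|x|<|q|^{-1}$. By the maximum principle, it does so on the whole annulus.

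This has two consequences. First, the continuation of $\psi_1(z)$ across the interval $(0,1)$ is a constant times $\psi_2(z+\tau)$. Second, its expansion at $z=0$ can be computed term by term. Let $\Delta=\wt m+\wt m'$, and write $\mc E(m,z)m'=\sum_jv_jz^{j-\Delta}$ with $v_j\in\Vbb(j)$. By the change of coordinate formula \cite{Hua97} and \eqref{eq:trace}, near $z=0$ the function $q^{-c/24}\psi_1$ is a constant times
\begin{align*}
G(z,\tau)=\eta(\tau)^{-c}\sum_jf_{v_j}(\tau)(2\pi iz)^{j-\Delta}.
\end{align*}

\textbf{Step 2.} Since $f_{v_j}$ has weight $w+j$ and $\eta(-1/\tau)^c=\tau^w\eta(\tau)^c$, we have
\begin{align*}
G(z/\tau,-1/\tau)=\tau^\Delta G(z,\tau).
\end{align*}
Take $\tau\in i\mathbb R_{>0}$. The map $z\mapsto z/\tau$ sends the vertical strip $0<\mathrm{Re}\,z<1$ onto the strip $-\mathrm{Im}(-1/\tau)<\mathrm{Im}\,z<0$. On the latter, $G(\cdot,-1/\tau)$ is given by $\psi_2$. So $\psi_1$ continues from the rectangle $0<\mathrm{Re}\,z<1$, $0<\mathrm{Im}\,z<\mathrm{Im}\,\tau$ to the vertical strip, where it is multiplied by a constant under $z\mapsto z+\tau$. Comparing this with the continuation found in Step 1, we obtain
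\begin{align}\label{eq:psi}
\psi_1=\mu\psi_2
\end{align}
for a constant $\mu$.

\textbf{Step 3.} Put $a=\mc Um$ and $a'=\mc Um'$. By linearity, \eqref{eq:psi} holds for arbitrary $a\in\Mbb$ and $a'\in\Mbb'$. By \eqref{eq:adj}, the coefficient of $q_1^h$ in $\psi_1$ and that of $q_2^h$ in $\psi_2$ are
\begin{align*}
\langle e^{L_1}e^{\pi iL_0}a',P_0a\rangle\qquad\text{and}\qquad\langle P_0a',e^{L_1}e^{\pi iL_0}a\rangle.
\end{align*}
Neither vanishes identically. So \eqref{eq:psi} forces $h=0$, and the two expressions are proportional. Take $a$ of weight $1$ and $a'$ of weight $0$. The first expression vanishes, so $\langle a',L_1a\rangle=0$. Thus $L_{-1}a'=0$. A nonzero vector killed by $L_{-1}$ generates a copy of the simple VOA $\Vbb$ \cite{Li94}. Hence $\Mbb'\simeq\Vbb$, and so $\Mbb\simeq\Vbb$.
\end{proof}

\begin{proof}[Proof of Thm. \ref{thm:main}]
Let $Z$ have finite rank. Props. \ref{pp:system}, \ref{pp:voa} and \ref{pp:C2} give a simple, self-contragredient, $C_2$-cofinite VOA $\Vbb$. If $Z$ is reflection positive, we choose $\Vbb$ unitary by Prop. \ref{pp:positive}.

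By \cite[Thm. 4.5]{McR26}, the grading-restricted generalized modules of such a VOA form a finite rigid tensor category. In characteristic $0$, the unit object of a finite tensor category has no nonsplit self-extension \cite[Thm. 4.4.1]{EGNO15}. By Prop. \ref{pp:unique}, all these modules are therefore direct sums of copies of $\Vbb$. They include all finitely generated weak modules \cite{Miy04}. So $\Vbb$ is holomorphic.

Finally, expand $Z_g$ and $Z_g^\Vbb$ at a sphere with $g$ pairs of points and M\"obius coordinates. By \eqref{eq:Phi} and (F3), both expansions are given by contractions of the genus-$0$ correlation functions of $\Vbb$. These sewings dominate $\Mbar_g$, so $Z_g=Z_g^\Vbb$.
\end{proof}

\section{Extremal partition functions in all genera}

We fix $k\geq1$. Let $\delta$ be the boundary divisor of the stack $\Mbar_g$.

\subsection{The gap conditions define a section on a thickened boundary}

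\begin{lm}\label{lm:defect}
Let $F$ be a local section of $\scr L$ such that $\scr S_{xy}F\equiv\sum_{j<n}q^jD_jZ\pmod{q^n}$. Let $F_n$ be the coefficient of $q^n$. Then $F_n-D_nZ$ is primary of weight $n$ at $x$ and at $y$.
\end{lm}

\begin{proof}
Subtract \eqref{eq:D} from the identities in Lemma \ref{lm:sew}-(2).
\end{proof}

\begin{lm}\label{lm:low}
Condition \eqref{eq:gap} holds automatically if one component is a sphere with a single marked point. The gap-$k$ condition in genus $1$ is equivalent to
\begin{align}\label{eq:genus1}
Z_1(q)\prod_{n\geq1}(1-q^n)^{-c}\equiv\prod_{n\geq2}(1-q^n)^{-1}\pmod{q^{k+1}}.
\end{align}
It has a solution if $k\leq c/24$.
\end{lm}

\begin{proof}
We use Lemma \ref{lm:defect} and induction on $n$. In the first case, the constant terms agree because $Z_0=1$. A primary function of weight $n>0$ on one-pointed spheres is zero: all coordinates are related by changes of coordinate, and rescaling $\zeta$ is an automorphism.

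Similarly, a primary function on two-pointed spheres is determined by its value at $\fk Q$. There $D_n1=\dim\Vir(n)$. So Example \ref{eg:tate} gives \eqref{eq:genus1}. Since $4\mid w$, the first $\lfloor w/12\rfloor+1$ coefficients of a modular form of weight $w$ can be prescribed freely.
\end{proof}

\begin{pp}\label{pp:boundary}
Let $g\geq2$, and suppose that $Z_0,\dots,Z_{g-1}$ satisfy the gap-$k$ conditions in genus $<g$. There is a section $s_g$ of $\scr L$ on the closed substack $(k+1)\delta$ such that $Z_g\in H^0(\Mbar_g,\scr L)$ satisfies the gap-$k$ condition if and only if
\begin{align*}
\boxed{~Z_g\big|_{(k+1)\delta}=s_g~}
\end{align*}
\end{pp}

\begin{proof}
\textbf{Step 1.} We first work over the curves with one node. The components of their normalizations have genus $<g$, so the right hand side of \eqref{eq:gap} is known. Let $O\subset\Mbar_g$ be an open substack with affine coarse space which contains no curve with two or more nodes.

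Suppose $F\in H^0(O,\scr L)$ satisfies \eqref{eq:gap} modulo $q^n$, where $n\leq k$. By Lemma \ref{lm:defect},
\begin{align*}
(F_n-D_nZ)\,(d\xi\otimes d\varpi)^{\otimes n}
\end{align*}
does not depend on the coordinates. It is also symmetric in $x,y$. The conormal line to $\delta$ is $T_x^*\otimes T_y^*$, with $q$ corresponding to $d\xi\otimes d\varpi$. So this expression is a section of $\scr L(-n\delta)$ on $O\cap\delta$. Lift it to $O$ and subtract it from $F$. Then \eqref{eq:gap} holds modulo $q^{n+1}$.

Starting from $F=0$, we get a solution of \eqref{eq:gap} on $O$. It is unique modulo $\scr L(-(k+1)\delta)$. Hence these solutions glue to a section $s_g$ on the open part of $(k+1)\delta$ where the curve has one node.

\textbf{Step 2.} We show that $s_g$ is regular at a stable curve $C$ with $r$ nodes. Choose an affine \'etale neighborhood $\mathrm{Spec}\,R$ of its pointed normalization in the moduli of that type, with local coordinates and a trivialization of $\scr L$. Sewing gives the versal deformation of $C$, and thus a flat morphism
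\begin{align*}
\mathrm{Spec}\,A\rightarrow\Mbar_g,\qquad A=R[[q_1,\dots,q_r]],
\end{align*}
under which $\delta$ pulls back to $q_1\cdots q_r=0$.

Let $D_n^{(i)}$ be the operator $D_n$ at the $i$-th pair of points. Let $\scr S_{\hat\imath}$ be the expansion along all the other pairs. By Lemma \ref{lm:sew}-(1), on the branch $q_i^{k+1}=0$ the section $s_g$ is
\begin{align*}
s^{(i)}=\sum_{n\leq k}q_i^n\,\scr S_{\hat\imath}D_n^{(i)}Z=\sum_{n\leq k}q_i^n\,D_n^{(i)}\scr S_{\hat\imath}Z.
\end{align*}
Here $Z$ is evaluated on the curve in which the $i$-th node is normalized and the others are smoothed. Its components have genus $<g$. So $\scr S_{\hat\imath}Z$ is a power series, and $s^{(i)}\in A/(q_i^{k+1})$.

Let $j\neq i$. Apply the gap conditions in genus $<g$ to the $j$-th pair. This gives
\begin{align*}
s^{(i)}\equiv\sum_{n,m\leq k}q_i^nq_j^m\,D_n^{(i)}D_m^{(j)}\scr S_{\hat\imath\hat\jmath}Z\pmod{q_j^{k+1}},
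\end{align*}
where $\scr S_{\hat\imath\hat\jmath}$ omits both pairs. The right hand side is symmetric in $i,j$. Thus $s^{(i)}$ and $s^{(j)}$ assign the same coefficient to each monomial whose exponents in $q_i$ and $q_j$ are both at most $k$. So all the $s^{(i)}$ come from one element of $A/(q_1\cdots q_r)^{k+1}$.

The one-node locus is schematically dense in the Cartier divisor $(k+1)\delta$, and regularity can be checked after a flat base change. So $s_g$ extends uniquely across $C$. The asserted equivalence follows from Step 1 and Lemma \ref{lm:low}.
\end{proof}

\subsection{Extending the section to $\Mbar_g$}

\begin{lm}\label{lm:vanishing}
Let $g\geq2$, $w>13$ and $w\geq11k+2$. Then $H^1\big(\Mbar_g,\scr L(-(k+1)\delta)\big)=0$.
\end{lm}

\begin{proof}
The canonical class of the stack $\Mbar_g$ is $K=13\lambda-2\delta$ \cite{HM82}. So our line bundle is $K+N$, where
\begin{align*}
N=(w-13)\lambda-(k-1)\delta=(w-11k-2)\lambda+(k-1)(11\lambda-\delta).
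\end{align*}
Both coefficients on the right are nonnegative, and one of them is positive. The class $\lambda$ is nef and big. By Cornalba and Harris \cite{CH88}, $11\lambda-\delta$ is nef, and $(8+4/g)\lambda-\delta$ has nonnegative degree on every complete curve not contained in $\delta$. The latter class is therefore pseudo-effective \cite{BDPP13}. Since $8+4/g<11$, the class $11\lambda-\delta$ is big. So $N$ is nef and big.

The claim is now Kawamata--Viehweg vanishing. To apply it to the stack, let $\pi:\Mbar_g\rightarrow M$ be the projective coarse space, and write $K=\pi^*(K_M+B)$. The pair $(M,B)$ is klt. The generic stabilizer acts trivially on $K$ and $N$, so we may view $N$ as a $\mathbb Q$-divisor on $M$. Then $\pi_*\scr O(K+N)=\scr O_M(K_M+\lceil N\rceil)$ and $0\leq\lceil N\rceil-N\leq B$. This sheaf has no higher cohomology by \cite[Thm. 2.70]{KM98}, and $\pi_*$ is exact.
\end{proof}

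\begin{thm}\label{thm:ext}
Let $c\geq32$, $1\leq k\leq c/24$ and $g\geq2$. Suppose that $Z_0,\dots,Z_{g-1}$ satisfy the gap-$k$ conditions in genus $<g$. Then the sections $Z_g$ satisfying the gap-$k$ condition in genus $g$ form a nonempty affine space under $H^0\big(\Mbar_g,\scr L(-(k+1)\delta)\big)$. In particular, partition functions with gap $k$ exist.
\end{thm}

\begin{proof}
We have $w\geq16$. If $k\geq2$, then $w\geq12k\geq11k+2$. So Lemma \ref{lm:vanishing} applies in all cases, and the restriction
\begin{align}\label{eq:res}
H^0(\Mbar_g,\scr L)\rightarrow H^0((k+1)\delta,\scr L)
\end{align}
is surjective. Apply Prop. \ref{pp:boundary}. Lemma \ref{lm:low} starts the induction on $g$.
\end{proof}

\section{Applications}

\subsection{Partition functions that do not come from VOAs}

\begin{thm}\label{thm:counter}
Let $c\geq32$ and $k=\lfloor c/24\rfloor$. There are linearly independent partition functions $Z^{(t)}$ ($t\in\Cbb$) with gap $k$, of which at most finitely many come from holomorphic VOAs. Moreover, $\dim H^0(\Mbar_g,\scr L)\geq\lfloor g/5\rfloor+1$ for all $g$.
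\end{thm}

\begin{proof}
\textbf{Step 1.} The trigonal divisor in $\Mbar_5$ has class $8\lambda-\delta_0-4\delta_1-6\delta_2$ \cite{HM82}, and the Picard group of $\Mbar_5$ is torsion-free \cite{AC87}. So $8\lambda-\delta$ has a nonzero section. So does $4\lambda$, namely the partition function of the $E_8$ lattice VOA. Since $w-8(k+1)\in4\Nbb$, there is a nonzero
\begin{align*}
J\in H^0\big(\Mbar_5,\scr L(-(k+1)\delta)\big).
\end{align*}

Choose $Z_0,\dots,Z_5$ by Thm. \ref{thm:ext}. Set $Z^{(t)}_g=Z_g$ for $g\leq4$, and $Z_5^{(t)}=Z_5+tJ$. For each $g>5$, fix a linear right inverse of \eqref{eq:res}, and let $Z_g^{(t)}$ be the image of $s_g$. On the one-node locus, $s_g$ depends linearly on $Z_{g-1}^{(t)}$ or bilinearly on $Z^{(t)}_h,Z^{(t)}_{g-h}$. By induction,
\begin{align}\label{eq:degree}
Z_g^{(t)}\text{ is a polynomial in $t$ of degree at most }g/5.
\end{align}

Let $r=\lfloor g/5\rfloor$. Restrict $Z_g^{(t)}$ to curves whose normalization has $r$ components of genus $5$, all others being spheres. The result is $(Z_5+tJ)^{\otimes r}$. The sections $Z_5$ and $J$ are linearly independent, since only $J$ vanishes on $\delta$. So any $r+1$ of the sections $Z_g^{(t)}$ are linearly independent. This proves the dimension bound and the linear independence of the $Z^{(t)}$.

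\textbf{Step 2.} Since $\scr SJ\neq0$, there is a closed diagram $\Gamma_1$, consisting of one sphere and five edges, such that $Z^{(t)}(\Gamma_1)$ has degree exactly $1$ in $t$. Cut one of its edges, of level $n$ say. Join $r$ copies of the result in a cycle to get a closed diagram $\Gamma_r$. It has $r$ spheres and $5r$ edges, so its sewing has genus $4r+1$. By \eqref{eq:degree}, the polynomial $p_r(t)=Z^{(t)}(\Gamma_r)$ has degree less than $r$ when $r\geq2$.

Suppose that $Z^{(t)}=Z^\Vbb$. The number $d=\dim\Vbb(n)$ is determined by $Z_1$, so it does not depend on $t$. The cut diagram defines an endomorphism $T$ of $\Vbb(n)$ with $\Tr\,T^r=p_r(t)$. By Newton's identities,
\begin{align*}
0=\Tr\,\Lambda^{d+1}T=\frac{p_1(t)^{d+1}}{(d+1)!}+\cdots,
\end{align*}
where each omitted term is a multiple of a product $p_{r_1}\cdots p_{r_l}$ with $\sum r_i=d+1$ and some $r_i\geq2$. The right hand side is thus a polynomial in $t$ of degree exactly $d+1$. So there are at most $d+1$ such values of $t$.
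\end{proof}

\subsection{Extremal VOAs}

\begin{co}\label{co:ext}
Let $c\geq32$. The set of partition functions with gap $\lfloor c/24\rfloor$ is uncountable. An extremal VOA of central charge $c$ exists if and only if one of them has finite rank. A unitary extremal VOA exists if and only if one of them is reflection positive.
\end{co}

\begin{proof}
If $Z^\Vbb$ has gap $k$, then $\dim\Vbb(n)=\dim\Vir(n)$ for $n\leq k$ by \eqref{eq:genus1}. So $\Vbb$ is extremal if and only if $Z^\Vbb$ has gap $\lfloor c/24\rfloor$. Now apply Thm. \ref{thm:main} and Thm. \ref{thm:counter}.
\end{proof}

Pulling these partition functions back to the permutation coverings of \cite{Gui21} gives candidate correlation functions for the twist fields of all permutations at once, with the degenerations required of an extremal theory. So Witten's test cannot exclude an extremal VOA for any permutation group, even in the cases $c\geq48$ where no such VOA is known.

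\end{document}
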